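\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent{\it #1.}\ }{\hfill$\diamondsuit$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{On automorphisms of complex surfaces which share\\
their measure of maximal entropy or their periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\small{\bf R\'esum\'e.} Les mesures d'entropie maximale de deux automorphismes d'entropie
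positive d'une surface k\"ahl\'erienne compacte sont \'etrang\`eres, sauf si ces automorphismes ont
un it\'er\'e commun ou sont tous deux de Kummer. Il en r\'esulte qu'un groupe non \'el\'ementaire
dont les orbites finies sont Zariski-denses est un groupe de Kummer.}

\medskip\noindent
{\small{\bf Abstract.} The measures of maximal entropy of two automorphisms of positive entropy of a
compact K\"ahler surface are mutually singular, unless the automorphisms have a common iterate or
are both Kummer examples. It follows that a non-elementary group whose finite orbits are Zariski
dense is a Kummer group. No parabolic element is required, and the field of definition is
arbitrary.}

\bigskip\noindent
{\bf Abridged version}

\medskip
An automorphism $f$ of positive entropy of a compact K\"ahler surface $X$ has a unique measure of
maximal entropy $\mu_f$. Does this measure, or the set of periodic points, determine $f$ up to
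iteration? The known exceptions come from tori. A group $\Gamma\subset\Aut(X)$ is a {\it Kummer
group} if there are a complex torus $A$, a finite group $G\subset\Aut(A)$ and a bimeromorphic
morphism $X\to A/G$ through which every element of $\Gamma$ is induced by an affine automorphism of
$A$ normalizing $G$. One calls $f$ a {\it Kummer example} if it generates a Kummer group. Cantat and
Dujardin \cite{CD1,CD2} obtained rigidity theorems of this kind for groups which contain parabolic
elements, and left the general case open. We settle it here.

If $\mu_f$ and $\mu_g$ are not mutually singular, and $f$, $g$ have no common iterate, zooming in
at a typical point produces a measure on $\C^2$ which is a product in two different ways. This
forces the conditional measures of $\mu_f$ to be Lebesgue measures, on complex lines or on real
lines. The first case is that of Kummer examples. To exclude the second, we borrow the method used
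by Zeghib \cite{Ze} for analytic actions of lattices: linearize near a fixed point, continue the
linearizing map to its {\it maximal domain}, and study the identifications made by the extended
map. Here the maximal domain is $\C^2$, and the identifications include a lattice of real
translations. So an iterate of $f$ is a quotient of a monomial map of $(\C^*)^2$, which is
impossible for an automorphism of a compact surface.

\begin{theorem}\label{measures}
Let $f$ and $g$ be automorphisms of positive entropy of a compact K\"ahler surface. Then $\mu_f$
and $\mu_g$ are mutually singular, unless $f^m=g^n$ for some non-zero integers $m,n$, or $f$ and
$g$ are both Kummer examples.
\end{theorem}

\begin{theorem}\label{periodic}
Let $f$ and $g$ be automorphisms of positive entropy of a compact K\"ahler surface. If their common
periodic points are Zariski dense, then $f^m=g^n$ for some non-zero integers $m,n$, or $f$ and $g$
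generate a Kummer group.
\end{theorem}

\begin{theorem}\label{orbits}
A non-elementary group of automorphisms of a compact K\"ahler surface whose finite orbits are
Zariski dense is a Kummer group.
\end{theorem}

\noindent\hrulefill

\medskip
After recalling the facts that we use (\S1) and the two model cases (\S2), we carry out the
linearization in \S\S3--4. The reduction to the model cases, and with it Theorem \ref{measures},
occupies \S\S5--6. Theorems \ref{periodic} and \ref{orbits} are deduced in \S\S7--8. Throughout,
$D_r$ is the disc of radius $r$ centred at $0$ in $\C$, and $\ell$ is the length measure on
$\R\subset\C$.

\paragraph{1. Slices of the Green currents.}
Let $f\in\Aut(X)$ have entropy $\log\lambda>0$. There are closed positive $(1,1)$-currents
$T^\pm=T_f^\pm$ with continuous local potentials such that $f^*T^\pm=\lambda^{\pm1}T^\pm$. Their
classes are nef, of square zero. For a K\"ahler form $\kappa$, the sequence
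$\lambda^{-n}(f^{\pm n})^*\kappa$ converges to a positive multiple of $T^\pm$. After normalization,
$\mu=\mu_f=T^+\wedge T^-$. This measure is ergodic, gives no mass to curves, and has Lyapunov
exponents $\chi^s<0<\chi^u$ \cite{Ca1,Ca2,DS}.

Call $f$ and $g$ {\it independent} if the four classes $[T_f^\pm]$, $[T_g^\pm]$ are pairwise
non-proportional. A group is {\it non-elementary} if it contains two independent elements, and this
forces $X$ to be projective \cite{CD3}. If $f$ and $g$ are not independent, then $X$ is a torus or
they have a common iterate. Indeed, unless $X$ is a torus, $\Aut(X)$ acts properly discontinuously
on the hyperbolic space in $H^{1,1}(X,\R)$ \cite{Ca2}, and the axes of $f$ and $g$ have a common
endpoint. The three theorems are trivial on a torus. So we may assume from now on that {\bf $X$ is
projective}, and that $f$ and $g$ are independent.

Facts (a) and (b) below go back to Bedford, Lyubich and Smillie \cite{BLS}. For projective surfaces
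see \cite{Ca1,Du}, and the account in \cite{CDu}.

\medskip
(a) For almost every $x$, the unstable manifold of $x$ is the image of an injective holomorphic
immersion $\xi^u_x:\C\to X$ with $\xi_x^u(0)=x$. Two such maps whose images meet differ by an affine
change of variable. We choose them measurably, with $\|(\xi_x^u)'(0)\|=1$. One has
$(\xi_x^u)^*T^-=0$, and the {\it unstable slice} $m_x^u=(\xi_x^u)^*T^+$ is a Radon measure on $\C$
without atoms, whose support contains $0$. The slices are, up to normalization, the conditional
measures of $\mu$. In particular, if $\mu(N)=0$, then $m^u_x((\xi^u_x)^{-1}N)=0$ for almost every
$x$. Writing $f^n\circ\xi^u_x(z)=\xi^u_{f^nx}(c_nz)$, we have
\begin{equation}\label{equiv}
m^u_{f^nx}=\lambda^n\,(c_n)_*m^u_x,\qquad \tfrac1n\log|c_n|\to\chi^u ,
\end{equation}
where $c_*$ denotes the image under multiplication by $c$. The same holds for the stable
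manifolds, with $m^s_x=(\xi_x^s)^*T^-$.

(b) Countably many {\it Pesin boxes} cover a set of full measure. Such a box $P$ is the
intersection, in a bidisc, of a compact lamination by horizontal graphs, which are pieces of
unstable manifolds, with a transverse compact lamination by vertical graphs, which are pieces of
stable manifolds. Thus $P$ is homeomorphic to the product of its traces on the two leaves through
any $x\in P$. For almost every $x\in P$, this homeomorphism identifies $\mu|_P$, up to a constant,
with the product of the restrictions of $m^u_x$ and $m^s_x$.

(c) (Cantat--Dupont \cite{CDu}) If $\chi^u=-\chi^s=\frac12\log\lambda$, then $f$ is a Kummer
example.

\medskip
Let $S$ be a closed positive $(1,1)$-current with continuous potentials and $[S]^2>0$. The
irreducible curves orthogonal to $[S]$ are finitely many, and their union $Z_S$ can be contracted.
Moreover $[S]$ is the sum of a K\"ahler class and of the class of an effective real divisor $D$
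supported on $Z_S$ (see \cite{Ka,CDu}). Hence $\kappa+[D]=S+dd^c\psi$, where $\kappa$ is a K\"ahler
form and $\psi$ is bounded above and finite off $Z_S$. Jensen's formula gives at once:

\begin{lemma}\label{jensen}
Let $\xi:\C\to X$ be holomorphic, with $\xi(0)\notin Z_S$. If $\xi^*S=0$, then $\xi$ is constant.
If $\xi^*S(D_R)\le CR$ for all $R$, then $\int_{D_R}\xi^*\kappa=O(R)$ as $R\to\infty$.
\end{lemma}

Put $T=T^++T^-$ and $Z=Z_T$. This set is $f$-invariant. Let $q:X\to Y$ be its contraction, and
identify $X\setminus Z$ with its image. The next lemma is a standard use of Zalcman's rescaling,
as in \cite{CDu}.

\begin{lemma}\label{normal}
Consider a family of holomorphic maps $\varphi$ from a domain of $\C$ to $X$, such that
$\varphi^*T$ gives mass at most $Cr$ to every disc of radius $r$. Then the maps $q\circ\varphi$
form a normal family.
\end{lemma}

\begin{proof}
Otherwise some rescalings $q\circ\varphi_k(z_k+r_kz)$, with $r_k\to0$, converge to a non-constant
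entire curve in $Y$. It lifts to an entire curve $\xi$ in $X$, not contained in $Z$. By continuity
of the potentials, $\xi^*T$ vanishes off the discrete set $\xi^{-1}(Z)$ and has no atoms. This
contradicts Lemma \ref{jensen}.
\end{proof}

\paragraph{2. Examples.}
For a Kummer example the slices are multiples of the area measure of $\C$, and $\mu_f$ is
equivalent to the volume. So the measures of two Kummer examples on the same surface are never
mutually singular, and Theorem \ref{measures} is sharp. Its conclusion concerns $f$ and $g$
separately, for the following reason. On a Kummer K3 surface, $\mu_f$ is the canonical volume, and
so $\mu_{hfh^{-1}}=\mu_f$ for every automorphism $h$, whether or not $h$ comes from the torus.

The other model is not compact. A hyperbolic matrix of $GL(2,\Z)$ acts monomially on $(\C^*)^2$.
All these maps have the same measure of maximal entropy, namely Haar measure on the unit torus, and
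their slices are length measures on real lines. Let us say that $f\in\Aut(X)$ is {\it of real type}
if, for almost every $x$, each of $m^u_x$ and $m^s_x$ is a multiple of the length on a real line
through $0$. We shall prove that this never happens.

\paragraph{3. Linearization, local and then global.}
In this section and the next, $f$ is assumed to be of real type. We change the normalization of the
parametrizations, so that $m^u_y=m^s_y=\ell$. They are then unique up to the sign of the variable,
and
$$f\circ\xi^u_y(z)=\xi^u_{fy}(\pm\lambda z),\qquad
f\circ\xi^s_y(w)=\xi^s_{fy}(\pm\lambda^{-1}w).$$
Fix an invariant set $X_0\subset X\setminus Z$ of full measure on which this holds, and whose
points are recurrent for both $f$ and $f^{-1}$. By (a), after removing countably many null sets, we
may assume that, for each $y\in X_0$, the points $\xi^u_y(s)$ and $\xi^s_y(s)$ belong to $X_0$ for
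almost every real $s$.

Let $\F^u$ be the closure of $\{q\circ\xi^u_y(\pm\,\cdot):y\in X_0\}$ in the space of holomorphic
maps from $\C$ to $Y$, and define $\F^s$ likewise. (Families of this kind were introduced by
Bedford and Smillie \cite{BS}.) By Lemma \ref{normal}, $\F^u$ is compact. It is stable under real
translations of the variable, and under $\varphi\mapsto f^n\circ\varphi(\lambda^{-n}\,\cdot)$ for
$n\in\Z$. Its members satisfy $\varphi^*T^+=\ell$ and $\varphi^*T^-=0$ on
$\varphi^{-1}(X\setminus Z)$. Furthermore,
\begin{equation}\label{unique}
\varphi\in\F^u,\quad\varphi(0)=y\in X_0\quad\Longrightarrow\quad
\varphi=q\circ\xi^u_y(\pm\,\cdot).
\end{equation}
To see this, write $\varphi$ as a limit of parametrizations $\xi_k$ of unstable manifolds, and let
$\zeta=0$ be an equation of the local unstable manifold of $y$. On a fixed small disc, each
$\zeta\circ\xi_k$ vanishes identically or nowhere, by (a). Hurwitz's theorem gives
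$\zeta\circ\varphi\equiv0$. So $\varphi=\xi^u_y\circ h$ near $0$, where the germ $h$ fixes $0$ and
pulls the current $\ell$ back to itself. Then $h$ is real with $|h'|=1$ on $\R$, that is,
$h(z)=\pm z$. The analogous statements hold for $\F^s$.

\begin{proposition}\label{chart}
There are a bidisc $B$ centred at $0$ and an injective holomorphic map $\Phi:B\to X\setminus Z$
such that:

1) for each $(s,t)\in B\cap\R^2$, the germs $\Phi(s+\cdot\,,t)$ and $\Phi(s,t+\cdot)$ extend to
members of $\F^u$ and $\F^s$ respectively;

2) the set $B_0=\Phi^{-1}(X_0)$ is a dense subset of $B\cap\R^2$, and contains almost every real
point of the form $(0,t)$ in $B$.
\end{proposition}

\begin{proof}
Fix $x\in X_0$. Take local coordinates on a neighbourhood of $x$ in $X\setminus Z$, ranging over
$D_{3r}^2$, in which $\xi^u_x(z)=(z,0)$ and $\xi^s_x(w)=(0,w)$. Let $N$ be a small open
neighbourhood of $x$. By compactness and (\ref{unique}), every $\varphi\in\F^u$ with
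$\varphi(0)\in N$ is as close as we wish to $\xi^u_x$ on $D_{2r}$, for one choice of the sign of
the variable. We always make this choice. Then $\varphi(D_{2r})$ contains an almost horizontal
graph over $D_r$, which we call a $u$-graph. Two $u$-graphs are equal or disjoint, since this holds
for pieces of unstable manifolds and passes to limits by Hurwitz's theorem. We define $s$-graphs in
the same way. Each $u$-graph meets each $s$-graph at exactly one point.

Let $y\in N$ be in the closure of $X_0$. There is $\varphi^u_y\in\F^u$ with $\varphi^u_y(0)=y$. It
is unique, because two such maps have the same graph and differ by a germ preserving $\ell$. It
therefore depends continuously on $y$. The same goes for $\varphi^s_y\in\F^s$.

Take $y,y'\in X_0$ close to $x$, and put $\Delta=\xi^u_y$, $\Delta'=\xi^u_{y'}$. For $s$ in a small
real interval $I$ around $0$, the $s$-graph through $\Delta(s)$ meets the $u$-graph of $y'$ at a
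point $\Delta'(a(s))$. The map $a:I\to\C$ is continuous and injective. We claim that {\it $a$ is an
isometry onto an interval of $\R$}. Since $\F^s$ is compact and $f^n$ contracts its parameter by
$\lambda^{-n}$,
\begin{equation}\label{asym}
\operatorname{dist}_Y\big(f^n\Delta(s),\,f^n\Delta'(a(s))\big)\longrightarrow0
\quad\text{as }n\to+\infty,\text{ uniformly in }s\in I.
\end{equation}
Let $s$ be such that $p=\Delta(s)\in X_0$, and let $n\to+\infty$ along a sequence for which
$f^np\to p$. By (\ref{unique}), after extraction, $f^n\Delta(s+\lambda^{-n}z)$ converges to
$\xi^u_p(\pm z)$. So (\ref{asym}) gives, for small real $z$,
\begin{equation}\label{limit}
f^n\Delta'\big(a(s+\lambda^{-n}z)\big)\longrightarrow\xi^u_p(\pm z).
\end{equation}
If $a(s)$ were not real, $(f^n\Delta')^*T$ would vanish on a fixed disc around $a(s)$. The maps
$q\circ f^n\Delta'$ would be equicontinuous there, by Lemma \ref{normal}, and the limit in
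(\ref{limit}) would not depend on $z$. This is absurd. Thus $a$ is real almost everywhere, hence
everywhere, and it is monotone.

Suppose in addition that $a$ is differentiable at $s$. The maps
$z\mapsto f^n\Delta'(a(s)+\lambda^{-n}z)$ belong to $\F^u$, and their values at $0$ tend to $p$.
After extraction they converge to $\xi^u_p(\pm z)$. So the limit in (\ref{limit}) is also
$\xi^u_p(\pm a'(s)z)$, whence $|a'(s)|=1$. As this holds almost everywhere, the monotone map $a$
does not decrease distances. Relation (\ref{asym}) is symmetric in $\Delta$ and $\Delta'$, so the
same is true of $a^{-1}$. The claim follows. It also holds with $u$ and $s$ exchanged.

Apply the claim with $y=x$ and $y'=(0,t)$, for real $t$ such that $(0,t)\in X_0$. Here $a(0)=0$, so
the $s$-graph through $(s,0)$ meets the $u$-graph through $(0,t)$ at
$\varphi^u_{(0,t)}(\pm s)$. By continuity this holds for all small real $t$, with the sign $+$.
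Exchanging $u$ and $s$, we can therefore define, for small real $s,t$,
$$\Phi(s,t)=\varphi^u_{(0,t)}(s)=\varphi^s_{(s,0)}(t).$$
When one variable is fixed and real, $\Phi$ extends holomorphically in the other to $D_{2r}$, with
a uniform bound. By Bernstein's theorem on separate analyticity (see \cite{JP}), $\Phi$ extends
holomorphically to a neighbourhood of $0$ in $\C^2$. Its derivative at $0$ is the identity, and 1)
is clear.

By the choice of $X_0$, for almost every $t$ the point $\Phi(0,t)$ is in $X_0$, and then so is
$\Phi(s,t)$ for almost every $s$. Finally let $y\in X_0$ be close to $x$. The claim, applied with
$y'=x$, shows that the $s$-graph of $y$ passes through a real point $(s,0)$. Likewise its $u$-graph
passes through a real point $(0,t)$. So $y=\Phi(s,t)$, which proves 2) if $B$ is small.
\end{proof}

Suppose that $p\in B_0$ and $f^m\Phi(p)\in\Phi(B)$. By Proposition \ref{chart} and (\ref{unique}),
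the derivative of $\Phi^{-1}f^m\Phi$ equals $\operatorname{diag}(\pm\lambda^m,\pm\lambda^{-m})$ at
all the points of $B_0$ near $p$. Being holomorphic, it is constant. Hence
\begin{equation}\label{return}
f^m\circ\Phi=\Phi\circ L\quad\text{on }B\cap L^{-1}B,
\end{equation}
where $L$ is a real affine map with this linear part. We call $L$ a {\it return map}. As $\Phi(p)$
is recurrent, there are return maps with $m>0$ large and $L(p)$ arbitrarily close to $p$. The
unique fixed point of such a map is real and arbitrarily close to $p$. Its image is a periodic
point of $f$, at which $\Phi$ linearizes $f^m$. We now determine the maximal domain of this
linearization.

\begin{proposition}\label{global}
The map $\Phi$ extends to a meromorphic map from $\C^2$ to $X$, and (\ref{return}) holds on $\C^2$
for every return map.
\end{proposition}

\begin{proof}
Write $B=D_\varepsilon^2$. For $w\in D_\varepsilon$, let $R(w)$ be the supremum of the numbers $R$
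such that $\Phi$ extends meromorphically to the product of $D_R$ by a neighbourhood of $w$. Then
$\{|z|<R(w)\}$ is the largest Hartogs domain over $D_\varepsilon$ to which $\Phi$ extends. As $X$
is projective, $\Phi$ is given by meromorphic functions. By Levi's theorem these extend to the
envelope of holomorphy. So the domain is pseudoconvex: $-\log R$ is subharmonic, or identically
$-\infty$.

Let $p=(0,t)\in B_0$. Since $\Phi(p)$ is recurrent for $f^{-1}$, there are return maps $L$ with $m$
arbitrarily large and $L^{-1}p$ close to $p$. The formula $f^m\circ\Phi\circ L^{-1}$ extends $\Phi$
to $L(B)$, which contains the product of a disc $D_{c\lambda^m}$, with $c>0$ fixed, by a
neighbourhood of $t$. Hence $R(t)=\infty$ for almost every real $t$. A subset of $\R$ of positive
length is not polar, so $R\equiv\infty$, and $\Phi$ extends to $\C\times D_\varepsilon$.

Now choose a return map $L$, with $m>0$ large, which sends $\C\times D_\varepsilon$ into
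$\C\times D_{\varepsilon/2}$. The formulas $f^{-km}\circ\Phi\circ L^k$, $k\ge0$, extend $\Phi$ to
an increasing sequence of domains whose union is $\C^2$. The last assertion follows from the
identity principle.
\end{proof}

\paragraph{4. The real case does not occur.}
It remains to examine the identifications made by $\Phi$.

\begin{theorem}\label{real}
No automorphism of positive entropy of a projective surface is of real type.
\end{theorem}

\begin{proof}
Let $\Lambda\subset\R^2$ be the group of real translations which leave $\Phi$ invariant. It is
discrete, as $\Phi$ is injective on $B$. Take two return maps $L$, $L'$ with different fixed
points. They do not commute, but their linear parts do, and so do the corresponding powers of $f$.
Their commutator is therefore a non-zero element of $\Lambda$.

Replace $L$ by its square and move the origin to its fixed point, which we may take in
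$B\cap\R^2$. Then $L=\operatorname{diag}(\rho,\rho^{-1})$, where $\rho=\lambda^m>1$. By
(\ref{return}), $L\Lambda=\Lambda$. Since $\pm1$ is not an eigenvalue, $\Lambda$ is a lattice of
$\R^2$, and the two axes are irrational with respect to it. Thus $\Phi$ descends to a meromorphic
map $\Psi$ on $\C^2/\Lambda\simeq(\C^*)^2$, where $L$ acts monomially.

\smallskip
{\it The map $\Psi$ is rational.} Let $\kappa$ be a K\"ahler form on $X$, and $u$ a
plurisubharmonic potential of $\Phi^*\kappa$ on $\C^2$. Convolve $u$, in the real directions, with
a non-negative test function on $\R^2$ of integral $1$ whose $\Lambda$-translates have constant
sum. We obtain a plurisubharmonic function $\bar u$, and $dd^c\bar u$ is the average of
$\Phi^*\kappa$ over the torus $\R^2/\Lambda$. The coefficients of this current depend only on
$(\im z,\im w)$. Because it is closed and positive, their real parts form the Hessian of a convex
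function, and their imaginary parts are constant. So
$$\bar u=\phi(\im z,\im w)+c\,\im(z\bar w)+\text{a pluriharmonic function},$$
with $\phi$ convex on $\R^2$. The term $\im(z\bar w)$ is harmonic on every complex line of real
direction $v$. Hence, up to a constant factor, the second derivative of $\phi$ along a line of
direction $v$ is the average of the area densities of $\Phi$ on the complex lines of direction $v$
lying above it. Almost all of these lines avoid the indeterminacy set, which is countable.

The entire curve $\Phi(\cdot,0)$ pulls $T$ back to $\ell$, by Proposition \ref{chart}. By Lemma
\ref{jensen}, its area on $D_R$ is at most $CR$ for large $R$. The function
$J=\|\partial\Phi/\partial z\|^2$, set equal to $0$ at the points of indeterminacy, is lower
semicontinuous and $\Lambda$-periodic. The horizontal flow on $\R^2/\Lambda$ is uniquely ergodic.
Denoting by $\bar J(y)$ the mean of $J$ on the torus $(iy,0)+\R^2/\Lambda$, we get from Fatou's
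lemma, for every $b>0$,
$$\int_{-b}^b\bar J(y)\,dy\ \le\ \liminf_{R\to\infty}\frac1{2R}\int_{-b}^b\int_{-R}^R
J(s+iy,0)\,ds\,dy\ \le\ C.$$
So the second derivative of $\phi$ along the first axis has finite mass, and $\phi$ grows at most
linearly on this axis. The same holds on the second axis. By convexity,
$$\phi(y_1,y_2)\le\tfrac12\phi(2y_1,0)+\tfrac12\phi(0,2y_2)\le C'(1+|y_1|+|y_2|).$$
Consequently the second derivative of $\phi$ has finite mass along every line. Take for $v$ the two
vectors of a basis of $\Lambda$. We find that $\Psi$ has finite area on almost every coordinate
curve $\C^*\times\{c\}$ and $\{c\}\times\C^*$, and is therefore rational on it. A meromorphic
function which is rational in each variable, for almost every value of the other, is rational
(Hurwitz). So $\Psi$ is rational. It is dominant, since $\Phi$ is injective on $B$.

\smallskip
{\it The contradiction.} The characters of $\C^2/\Lambda$ are the functions
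$\chi_k=\exp 2\pi i(k_1z+k_2w)$, for $k$ in the dual lattice. Consider the monomial valuation
$$\nu\Big(\sum a_k\chi_k\Big)=\min\{k_1:a_k\ne0\}$$
on the field of rational functions of $\C^2/\Lambda$. It satisfies $\nu(F\circ L)=\rho\,\nu(F)$.
This field is a finite extension of $\C(X)$, through $\Psi$. Hence $\nu$ restricts to a non-trivial
real valuation of $\C(X)$, with $\nu(F\circ f^m)=\rho\,\nu(F)$. As $X$ is projective, $\nu$ has a
centre on $X$, which is a point or a curve. The automorphism $f^m$ fixes this centre, so it
preserves the maximal ideal $\mathfrak m$ of its local ring. This ideal is finitely generated, so
the minimum of $\nu$ on $\mathfrak m$ is a positive real number. It cannot be equal to its own
product by $\rho$.
\end{proof}

\paragraph{5. Measures which are products in two ways.}
By the theorem of Kac, Bernstein, Darmois and Skitovich, a probability measure with independent
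coordinates in two bases in general position is Gaussian. We need a weak substitute for infinite
measures.

\begin{proposition}\label{twice}
Let $z,w,z',w'$ be pairwise independent complex linear forms on $\C^2$. Let $\tau\ne0$ be a Radon
measure which equals $\alpha\otimes\beta$ in the coordinates $(z,w)$, and which is also a product
in the coordinates $(z',w')$. If $\alpha$ has no atoms, there is $d\in\{1,2\}$ such that each of
$\alpha$ and $\beta$ fails to be singular with respect to the Lebesgue measure of some real affine
subspace of dimension $d$.
\end{proposition}

\begin{proof}
For a bounded random variable $A$ in $\C$ or $\C^2$, let $H_k(A)$ be its Shannon entropy for the
partition into dyadic cubes of side $2^{-k}$. The signs $\lesssim$ and $\approx$ denote relations
which hold up to an additive constant independent of $k$. A Lipschitz image of $A$ has entropy
$\lesssim H_k(A)$. Recall that the mutual information is
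$$I(A;B)=\sup_k\big(H_k(A)+H_k(B)-H_k(A,B)\big).$$
It is finite if the law of $(A,B)$ is bounded by a multiple of a product of probability measures.
If it is finite, this law is absolutely continuous with respect to the product of its marginals.
For independent $A,B$ we have $H_k(A+B)\gtrsim H_k(A)$, and, by considering $I(A+B;B)$,
\begin{equation}\label{ac}
H_k(A+B)\approx H_k(A)\ \Longrightarrow\
\operatorname{law}(A+b)\ll\operatorname{law}(A+B)\ \text{ for almost every value $b$ of $B$}.
\end{equation}
For independent $A,B,C$, the inequalities of Kaimanovich--Vershik and Ruzsa \cite{KV,Tao}, applied
to the variables rounded to the dyadic grid, give
\begin{equation}\label{ruzsa}
\max\{H_k(A+B+C),\,H_k(A-B)\}+H_k(C)\ \lesssim\ H_k(A+C)+H_k(B+C).
\end{equation}

Rescale $z$ and $w$ so that $z'=z+w$. Restrict $\tau$ to a product of two discs, of positive mass,
and normalize. The four forms become random variables $Z,W,Z',W'$. The first two are independent,
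and $I(Z';W')<\infty$ by the second product structure. Any two of the four have joint entropy
$\approx H_k(Z)+H_k(W)$. By subadditivity, each of $H_k(Z')$, $H_k(W')$ is $\gtrsim$ each of
$H_k(Z)$, $H_k(W)$. On the other hand $H_k(Z')+H_k(W')\lesssim H_k(Z)+H_k(W)$. Therefore, putting
$h_k=H_k(Z)$,
$$H_k(W)\approx H_k(Z+W)\approx h_k .$$
By (\ref{ruzsa}) with $C=W$, the sum of two independent copies of $Z$ has entropy $\approx h_k$. By
(\ref{ruzsa}) with $C=Z$ and induction, so has every finite non-empty sum of independent copies of
$Z$ and $W$. So has the difference of two independent such sums, again by (\ref{ruzsa}).

Let $\sigma$ be the law of the difference of two independent copies of $Z+W$, and put
$\eta=\sum_{n\ge1}2^{-n}\sigma^{*n}$. By (\ref{ac}), for $\eta$-almost every $t$ the translate of
$\eta$ by $t$ is absolutely continuous with respect to $\eta$. As $\eta$ is symmetric, it is
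equivalent to $\eta$. So the Borel subgroup $G\subset\C$ of the translations which preserve the
class of $\eta$ has full $\eta$-measure.

By Mackey's theorem \cite[\S7]{Ma}, a standard Borel group with a quasi-invariant probability
measure has a second countable locally compact group topology, with the same Borel sets, for which
this measure is equivalent to Haar measure. The inclusion of $G$ in $\C$ is a Borel homomorphism,
hence is continuous. Being injective, it makes $G$ a Lie group. So $G$ is a countable union of
cosets of a real subspace $V\subset\C$, and $\eta$ is absolutely continuous with respect to the sum
of their Lebesgue measures. By (\ref{ac}) again, some translate of the law of $Z$, and some
translate of the law of $W$, are absolutely continuous with respect to $\sigma$, hence to $\eta$.
We take $d=\dim V$, which is not $0$ because $Z$ has no atoms.
\end{proof}

\paragraph{6. Tangent measures.}
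We return to an arbitrary $f$, and to the normalization of (a). The idea of comparing two invariant
measures through their blow-ups at typical points is borrowed from Hochman \cite{Ho}. Say that the
unstable slices are {\it flat of dimension $d$} if almost every $m^u_x$ is a Lebesgue measure on a
real linear subspace of dimension $d$.

\begin{lemma}\label{dicho}
Let $d\in\{1,2\}$. Either the unstable slices are flat of dimension $d$, or almost every $m^u_x$ is
singular with respect to the Lebesgue measure of every real affine subspace of dimension $d$. The
same holds for the stable slices.
\end{lemma}

\begin{proof}
Let $E_d$ be the set of points $x$ such that $R^d\,R_*m^u_x$ converges, as $R\to+\infty$, to a
non-zero Lebesgue measure on a subspace of dimension $d$. It is invariant by (\ref{equiv}), so it
has measure $0$ or $1$. If it is null, (a) and the Lebesgue--Besicovitch differentiation theorem
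give the second alternative.

Suppose that it has full measure. By the theorems of Lusin and Poincar\'e, for almost every $x$
there is a sequence $n\to\infty$ along which $m^u_{f^nx}\to m^u_x$. By (\ref{equiv}), $m^u_x$ is
then a non-zero limit of multiples of $(c_n)_*m^u_x$, with $|c_n|\to\infty$. For $x\in E_d$, such a
limit is a Lebesgue measure on a subspace of dimension $d$.
\end{proof}

A {\it tangent measure} of $\mu$ at $x$ is a non-zero Radon measure on $T_xX$ which, in a chart
centred at $x$, is a vague limit of measures $b_k(R_k)_*\mu$, with $b_k>0$ and $R_k\to+\infty$.
Tangent measures are unchanged if one modifies $\mu$ by a signed measure whose total variation on
the ball $B(x,r)$ is $o(\mu(B(x,r)))$. Let $E^u_x$ and $E^s_x$ be the Oseledets directions.

\begin{proposition}\label{zoom}
Let $E\subset X$ be a set of full measure. For almost every $x$:

1) every tangent measure at $x$ is a product with respect to $T_xX=E^u_x\oplus E^s_x$;

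2) one of them is $\alpha\otimes\beta$, where $\alpha$ and $\beta$ are the images of $m^u_y$ and
$m^s_{y'}$ under complex linear isomorphisms, for some $y,y'\in E$.
\end{proposition}

\begin{proof}
Almost every $x$ lies in a Pesin box $P$ which has density $1$ at $x$ for each of the measures
$\mu$, $m^u_x$ and $m^s_x$. Let $\Pi(a,b)$ be the intersection of the stable leaf of $P$ through
$\xi^u_x(a)$ with the unstable leaf through $\xi^s_x(b)$. The tangent lines to the two laminations
vary continuously. So, in a chart centred at $x$,
$$\Pi(a,b)=a\,(\xi^u_x)'(0)+b\,(\xi^s_x)'(0)+o(|a|+|b|).$$
By (b), the tangent measures of $\mu$ at $x$ are thus those of $m^u_x\otimes m^s_x$ at $0$. A
non-zero vague limit of products is a product, which proves 1).

Choose a compact set $K\subset E$ of measure greater than $1-\varepsilon$, on which $m^u_y$ and
$m^s_y$ depend continuously on $y$. Let $M$ be a bound for $\log\|Df^{\pm1}\|$. For $t>0$, let
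$n(t)$ be the first integer $n\geq0$ with $\log|c_n|\ge t$, so that
$t\le\log|c_{n(t)}|\le t+M$. The function $n(t)$ takes each value on a set of length at most $M$,
and $n(t)\sim t/\chi^u$. By Birkhoff's theorem, the set of $t$ with $f^{n(t)}x\notin K$ has upper
density at most $M\varepsilon/\chi^u$. Define $n'(t)$ in the same way for $f^{-1}$ and the stable
direction. If $\varepsilon$ is small, there is a sequence $t\to\infty$ along which $f^{n(t)}x$ and
$f^{-n'(t)}x$ both lie in $K$. By (\ref{equiv}),
$$\lambda^{n(t)}(e^t)_*m^u_x=\big(e^t/c_{n(t)}\big)_*\,m^u_{f^{n(t)}x}.$$
After extraction this converges to $c_*m^u_y$, for some $y\in K$ and $c\in\C^*$. The same holds for
the stable factor, with the same $t$. This proves 2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{measures}]
Assume that $f$ and $g$ are independent, and that their measures are not mutually singular. Write
$\mu_g=\theta\mu_f+\mu'$, with $\mu'$ singular with respect to $\mu_f$. The set
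$\Omega=\{\theta>0\}$ has positive $\mu_f$-measure, and its $\mu_g$-null subsets are $\mu_f$-null.
By the differentiation theorem, $\mu_f$ and $\mu_g$ have the same tangent measures at almost every
$x\in\Omega$.

We first check that the four Oseledets directions of $f$ and $g$ are distinct at almost every
$x\in\Omega$. Replacing $f$ or $g$ by its inverse, it suffices to compare the two unstable
directions. Put $S=T^-_f+T^-_g$. By independence and the Hodge index theorem, $[S]^2>0$.

Suppose that the two unstable manifolds of $x$ have the same germ at $x$. They are then two open
copies of $\C$ in the connected Riemann surface obtained by analytic continuation of this germ of
curve. Such a surface is $\C$ or $\mathbb P^1$, so they coincide up to a point. By (a), $S$
vanishes on them, and $x\in Z_S$ by Lemma \ref{jensen}. Hence the two germs differ for almost every
$x\in\Omega$.

Now let $x$ lie in a Pesin box $P$ for $f$ and in a Pesin box $P'$ for $g$, the two germs being
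tangent and distinct. Choose coordinates centred at $x$ in which the unstable leaf of $P'$ through
$x$ is the first axis. The leaf $\Delta$ of $P$ through $x$ is the graph of a function
$\gamma(\zeta)$ which vanishes at $0$ to a finite order. The other unstable leaves of $P'$ near $x$
are graphs, over a fixed disc, of nowhere vanishing functions $\delta$ with $|\delta|<1$. Harnack's
inequality gives $|\delta'/\delta|\le C\log(1/|\delta|)$ near $0$. A tangency with $\Delta$ at a
small $\zeta\ne0$ would imply $1/|\zeta|\le C'\log(1/|\zeta|)$, which is false. So $x$ is isolated
among the tangencies of $\Delta$ with the unstable lamination of $P'$ (this is a lemma of
\cite{BLS}). Each leaf of $P$ thus contains only countably many such points $x$. They form a null
set by (b), as the slices have no atoms.

Let $E$ be a set of full $\mu_f$-measure on which each of the singularity assertions of Lemma
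\ref{dicho} that holds almost everywhere is satisfied. At a typical $x\in\Omega$, take the tangent
measure $\alpha\otimes\beta$ given by part 2) of Proposition \ref{zoom} for $f$. By part 1),
applied to $g$, it is also a product for the Oseledets splitting of $g$. Proposition \ref{twice}
and the choice of $E$ now show that the stable and unstable slices of $f$ are flat, of the same
dimension $d$.

Theorem \ref{real} excludes $d=1$. So $m^u_x$ is a multiple $b(x)$ of the area measure, and
(\ref{equiv}) reads $b(f^nx)=\lambda^n|c_n|^{-2}b(x)$. By recurrence,
$\chi^u=\frac12\log\lambda$. Similarly $\chi^s=-\frac12\log\lambda$. By (c), $f$ is a Kummer
example. By symmetry, so is $g$.
\end{proof}

The same tools give a statement about a single automorphism.

\begin{corollary}
Let $f$ be an automorphism of positive entropy of a projective surface $X$. Then $\mu_f$ is
singular with respect to the area measure of every real surface of class $C^1$ in $X$, for instance
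of $X(\R)$ if $X$ is real.
\end{corollary}

\begin{proof}
Otherwise, on a set of positive measure, all tangent measures are Lebesgue measures on a real
plane. If such a measure is a product $\alpha\otimes\beta$ without atoms in either factor, then
$\alpha$ and $\beta$ are Lebesgue measures on real lines. By Proposition \ref{zoom} and Lemma
\ref{dicho}, $f$ is of real type. This contradicts Theorem \ref{real}.
\end{proof}

For rational maps of the sphere, the question answered by Theorem \ref{measures} was studied by
Levin and Przytycki \cite{LP}. For projective surfaces, the closest results are those of Cantat and
Dujardin \cite{CD1,CD2}. They concern a measure invariant under the whole group generated by $f$
and $g$, and require either a parabolic element in this group or a real structure. Roda \cite{Ro}
has studied hyperbolic stationary measures without the parabolic hypothesis. In Theorem
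\ref{measures} no measure is assumed invariant, or stationary, under both maps.

\paragraph{7. First application: common periodic points.}
The passage from periodic points to measures follows the usual scheme of arithmetic
equidistribution, with the canonical heights of Kawaguchi \cite{Ka}. We use the following form of
the theorems of Yuan and Zhang \cite[\S\S5.3--5.4]{YZ}. Let $U$ be a quasi-projective variety over
a number field $k\subset\C$. Let $\overline N$ be an adelic line bundle on $U$ which is a limit,
for the boundary topology, of nef hermitian $\Q$-line bundles on projective models, and which has
positive degree. Then the Galois orbits of any generic sequence of points of height zero
equidistribute in $U(\C)$ towards $c_1(\overline N)^{\dim U}/\deg\overline N$.

\begin{lemma}\label{equi}
If the common periodic points of $f$ and $g$ are Zariski dense in the projective surface $X$, there
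is an automorphism $\sigma$ of the field $\C$ such that $\mu_{f^\sigma}=\mu_{g^\sigma}$ on
$X^\sigma$.
\end{lemma}

\begin{proof}
The triple $(X,f,g)$ and a very ample line bundle $H$ are defined over a finitely generated field.
Spread them out to a smooth projective family $\mathcal X\to\mathcal S$ with two automorphisms.
Here $\mathcal S$ is normal, affine, flat and of finite type over $\Z$, and its generic fibre is a
geometrically irreducible variety $S$ of dimension $e\ge0$ over a number field $k\subset\C$. We
shrink $\mathcal S$ when needed. We may assume that $S$ has a quasi-finite map to
$\mathbb G_m^e$. Let $\overline H_0$ be the pull-back of $\mathcal O_{\mathbb P^e}(1)$, with its
Weil metrics. It is nef, and the points of $S$ lying above torsion points have height zero and are
Zariski dense. The measure $\omega=c_1(\overline H_0)^e$ on $S(\C)$ is non-zero and gives no mass
to proper subvarieties. Let $\overline H$ be a nef hermitian extension of $H$ to a projective model
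of $\mathcal X$.

The iterates of $H$ under $f^*$ span a finite-dimensional subspace of the rational Picard group of
the generic surface. Let $\mathbf A$ be the matrix of $f^*$ in a basis $\mathbf L$ of this subspace
containing $H$. Apart from the simple eigenvalue $\lambda$, its eigenvalues have modulus at most
$\sqrt\lambda$. So $\lambda^{-n}\mathbf A^n$ converges. Choose hermitian extensions
$\overline{\mathbf L}$ of the basis. After shrinking $\mathcal S$, we have
$f^*\overline{\mathbf L}=\mathbf A\overline{\mathbf L}+\overline{\mathbf V}$, where the components
of $\overline{\mathbf V}$ are arithmetic divisors supported above the boundary of $\mathcal S$.
They lie between $-\overline E$ and $\overline E$, for some boundary divisor $\overline E$ pulled
back from the base, hence $f$-invariant. The identity
$$\lambda^{-n}(f^n)^*\overline{\mathbf L}=\lambda^{-n}\mathbf A^n\,\overline{\mathbf L}
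+\sum_{j<n}\lambda^{-n}\mathbf A^{n-1-j}\,(f^j)^*\overline{\mathbf V}$$
then shows that its left side converges for the boundary topology, on an open subset of
$\mathcal X$ where $\mathbf L$ is trivial. Do the same for $f^{-1}$, $g$ and $g^{-1}$, and let $U$
be the generic fibre over $\Z$ of a common such open set. For positive rationals
$r_n\sim\lambda^{-n}$, we obtain a nef adelic line bundle on $U$,
$$\overline L_f=\lim_n\ r_n\big((f^n)^*\overline H+(f^{-n})^*\overline H\big).$$
Its height vanishes at the periodic points of $f$. Its curvature has continuous potentials. On the
fibre above $s\in S(\C)$, this curvature is a positive combination of $T^+_{f_s}$ and $T^-_{f_s}$,
whose square is a constant multiple of $\mu_{f_s}$. Define $\overline L_g$ likewise.

The common periodic points of $f$ and $g$ in the fibres above the points of height zero of $S$ are
Zariski dense in $U$. Choose a generic sequence among them. It has height zero for
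$\overline L_f+j\overline H_0$ and for $\overline L_g+j\overline H_0$, for all $j\ge1$. These
bundles have positive degree. So all the measures $c_1(\overline L_f+j\overline H_0)^{e+2}$ and
$c_1(\overline L_g+j\overline H_0)^{e+2}$ are multiples of one and the same measure. They are
polynomials of degree $e$ in $j$. Comparing their leading coefficients, we see that
$\int\mu_{f_s}\,d\omega(s)$ and $\int\mu_{g_s}\,d\omega(s)$ are proportional. Hence
$\mu_{f_s}=\mu_{g_s}$ for $\omega$-almost every $s$. Almost every $s$ lies on no proper subvariety
defined over $k$, and the fibre above such a point is conjugate to $(X,f,g)$ by an automorphism of
$\C$.
\end{proof}

Let $f$ be a Kummer example, with data $X\to A/G$. Write $A/G=\C^2/K$, with $K$ a discrete group of
affine maps, and let $\Phi_f:\C^2\dashrightarrow X$ be the induced meromorphic map. The group $K$
consists of all the affine maps which preserve $\Phi_f$. We may assume that $A$ is the quotient of
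$\C^2$ by all the translations in $K$. If $h\in\Aut(X)$ satisfies $h\circ\Phi_f=\Phi_f\circ M$ with
$M$ affine, then $M$ normalizes $K$. So $h$ is induced by an affine automorphism of $A$ normalizing
$G$.

\begin{lemma}\label{mm}
Let $f$ and $g$ be Kummer examples of positive entropy on a projective surface, whose common
periodic points are Zariski dense. Then $\Phi_g=\Phi_f\circ M$ for some affine automorphism $M$ of
$\C^2$.
\end{lemma}

\begin{proof}
Let $A$ and $A'$ be the two abelian surfaces, with their generically finite rational maps to $X$.
The lifts of $f$ and $g$ are hyperbolic affine maps. Taking fixed points as origins, their periodic
points are the torsion points. The fibre product of $A$ and $A'$ over a small Zariski open subset
of $X$ has a component whose closure $W\subset A\times A'$ contains a Zariski dense set of torsion
points. By Raynaud's theorem \cite{Ra}, $W$ is a translate of an abelian subvariety. As it is a
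surface which dominates both factors, it is the image of the graph of an affine automorphism $M$ of
$\C^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{periodic}]
Suppose that $f$ and $g$ have no common iterate. By \S1 we may assume that $X$ is projective. Lemma
\ref{equi} and Theorem \ref{measures} show that $f^\sigma$ and $g^\sigma$ are Kummer examples. This
is an algebraic property, so $f$ and $g$ are Kummer examples too. By Lemma \ref{mm}, $g$ acts
affinely through $\Phi_f$. Hence $f$ and $g$ generate a Kummer group.
\end{proof}

Theorem \ref{periodic} is the counterpart, for compact surfaces, of the theorems of Baker and
DeMarco \cite{BD} on rational maps, of Dujardin and Favre \cite{DF} on H\'enon maps, and of Abboud
\cite{Ab} on affine surfaces.

\paragraph{8. Second application: finite orbits.}
Cantat and Dujardin \cite{CD2} proved Theorem \ref{orbits} for groups which are defined over a
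number field and contain a parabolic element. They also obtained finiteness results over $\C$, under
the same parabolic hypothesis, in the absence of invariant curves. The general statement now follows
quickly.

\medskip
\begin{proof}[Proof of Theorem \ref{orbits}]
Let $f$ and $g$ be independent elements of the group $\Gamma$. They have no common iterate, and
every point with finite $\Gamma$-orbit is periodic for both. By Theorem \ref{periodic}, $f$ is a
Kummer example. For $h\in\Gamma$, the conjugate $hfh^{-1}$ is a Kummer example with associated map
$h\circ\Phi_f$, and it shares a Zariski dense set of periodic points with $f$. Lemma \ref{mm} gives
$h\circ\Phi_f=\Phi_f\circ M$, with $M$ affine. So all of $\Gamma$ is induced by affine
automorphisms of the torus attached to $f$.
\end{proof}

\begin{corollary}
Let $\Gamma$ be a non-elementary group of automorphisms of a compact K\"ahler surface, which is not
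a Kummer group. Outside a $\Gamma$-invariant curve, possibly empty, $\Gamma$ has only finitely many
finite orbits.
\end{corollary}

\begin{proof}
The Zariski closure of the union of the finite orbits is invariant, and is not the whole surface.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ab} M. Abboud, On the rigidity of periodic points for automorphisms of affine surfaces,
preprint (2024).
\bibitem{BD} M. Baker, L. DeMarco, Preperiodic points and unlikely intersections, Duke Math. J. 159
(2011).
\bibitem{BLS} E. Bedford, M. Lyubich, J. Smillie, Polynomial diffeomorphisms of $\C^2$. IV: The
measure of maximal entropy and laminar currents, Invent. Math. 112 (1993).
\bibitem{BS} E. Bedford, J. Smillie, Polynomial diffeomorphisms of $\C^2$. VIII: Quasi-expansion,
Amer. J. Math. 124 (2002).
\bibitem{Ca1} S. Cantat, Dynamique des automorphismes des surfaces K3, Acta Math. 187 (2001).
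\bibitem{Ca2} S. Cantat, Dynamics of automorphisms of compact complex surfaces, in {\it Frontiers
in complex dynamics}, Princeton Univ. Press, 2014.
\bibitem{CD1} S. Cantat, R. Dujardin, Random dynamics on real and complex projective surfaces,
J. Reine Angew. Math. 802 (2023).
\bibitem{CD2} S. Cantat, R. Dujardin, Finite orbits for large groups of automorphisms of projective
surfaces, Compos. Math. 160 (2024).
\bibitem{CD3} S. Cantat, R. Dujardin, Dynamics of automorphism groups of projective surfaces:
classification, examples and outlook, preprint (2023).
\bibitem{CDu} S. Cantat, C. Dupont, Automorphisms of surfaces: Kummer rigidity and measure of
maximal entropy, J. Eur. Math. Soc. 22 (2020).
\bibitem{DS} T.-C. Dinh, N. Sibony, Green currents for holomorphic automorphisms of compact
K\"ahler manifolds, J. Amer. Math. Soc. 18 (2005).
\bibitem{Du} R. Dujardin, Laminar currents and birational dynamics, Duke Math. J. 131 (2006).
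\bibitem{DF} R. Dujardin, C. Favre, The dynamical Manin--Mumford problem for plane polynomial
automorphisms, J. Eur. Math. Soc. 19 (2017).
\bibitem{Ho} M. Hochman, Geometric rigidity of $\times m$ invariant measures, J. Eur. Math. Soc. 14
(2012).
\bibitem{JP} M. Jarnicki, P. Pflug, {\it Separately analytic functions}, European Math. Soc., 2011.
\bibitem{KV} V. Kaimanovich, A. Vershik, Random walks on discrete groups: boundary and entropy,
Ann. Probab. 11 (1983).
\bibitem{Ka} S. Kawaguchi, Projective surface automorphisms of positive topological entropy from an
arithmetic viewpoint, Amer. J. Math. 130 (2008).
\bibitem{LP} G. Levin, F. Przytycki, When do two rational functions have the same Julia set?, Proc.
Amer. Math. Soc. 125 (1997).
\bibitem{Ma} G. W. Mackey, Borel structure in groups and their duals, Trans. Amer. Math. Soc. 85
(1957).
\bibitem{Ra} M. Raynaud, Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de torsion, in
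{\it Arithmetic and geometry I}, Progr. Math. 35, Birkh\"auser, 1983.
\bibitem{Ro} M. Roda, Classifying hyperbolic ergodic stationary measures on compact complex
surfaces with large automorphism group, preprint (2024).
\bibitem{Tao} T. Tao, Sumset and inverse sumset theory for Shannon entropy, Combin. Probab. Comput.
19 (2010).
\bibitem{YZ} X. Yuan, S.-W. Zhang, {\it Adelic line bundles on quasi-projective varieties},
arXiv:2105.13587.
\bibitem{Ze} A. Zeghib, Quelques remarques sur les actions analytiques des r\'eseaux des groupes de
Lie de rang sup\'erieur, arXiv:math/9903002.
\end{thebibliography}

\end{document}
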